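\documentclass[a4paper,reqno,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\usepackage{enumitem}
\usepackage[colorlinks=true]{hyperref}
\setlist[enumerate]{label=\normalfont(\alph*),itemsep=0pt}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{Thm}[equation]{Theorem}
\newtheorem{Prop}[equation]{Proposition}
\newtheorem{Lemma}[equation]{Lemma}
\newtheorem{Cor}[equation]{Corollary}
\newtheoremstyle{par}{1em}{1em}{}{}{\bfseries}{.}{ }{\thmnumber{#2}}
\theoremstyle{par}
\newtheorem{Par}[equation]{}

\newcommand{\Z}{\mathbf Z}
\newcommand{\Q}{\mathbf Q}
\newcommand{\F}{\mathbf F}
\newcommand{\A}{\mathbf A}
\newcommand{\PP}{\mathbf P}
\newcommand{\Gm}{\mathbf G_m}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\ord}{ord}

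\title{\textbf{Undecidability of Abhyankar's problem for tori}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}\noindent
Abhyankar asked which finite groups are Galois groups of \'etale covers of the complement of $n+1$ general hyperplanes in $\PP^n$, over an algebraically closed field of characteristic $p$. Harbater and van der Put disproved his conjectural answer, leaving open what should replace it. We show that for $p$ odd and $n\geq4$, no algorithm recognises these groups. The proof encodes Hilbert's tenth problem in the Newton polytopes of Artin--Schreier covers.
\end{abstract}

\section*{Introduction}
Let $k$ be an algebraically closed field of characteristic $p>0$. For a connected $k$-variety $X$, write $\pi_A(X)$ for the set of isomorphism classes of finite quotients of the \'etale fundamental group $\pi_1(X)$. Abhyankar's problem is to describe this set in group-theoretic terms. The basic example in higher dimension is the complement $\Gm^r\times\A^{n-r}$ of $r+1\leq n+1$ hyperplanes in general position in $\PP^n$. We prove that already here the problem has no effective solution.

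\begin{thm}\label{Thm main}
Assume that $p$ is odd, and let $X=\Gm^r\times\A^{n-r}$ with $n\geq r\geq4$. There is no algorithm that decides, from the multiplication table of a finite group $G$, whether $G\in\pi_A(X)$. In fact, the set of finite groups outside $\pi_A(X)$ is not recursively enumerable.
\end{thm}

The field and the variety are fixed in this statement, and only the group varies. The second assertion means that no effective list of necessary conditions for membership of $\pi_A(X)$ can be sufficient. The same result holds for every normal toric variety with a torus factor of dimension at least $4$; see Theorem~\ref{Thm toric}.

Write $p(G)$ for the subgroup generated by the $p$-subgroups of $G$. For a smooth affine curve, Abhyankar conjectured \cite{Abh57}, and Raynaud \cite{Ray} and Harbater \cite{Har} proved, that $G$ occurs if and only if $G/p(G)$ occurs over a complex curve of the same type. Abhyankar later made corresponding local and global conjectures in higher dimension \cite{Abh97,Abh01}. The global one predicts that $G\in\pi_A(\Gm^r\times\A^{n-r})$ if and only if $G/p(G)$ is abelian on at most $r$ generators. For $r\leq1$ this follows from the case of curves. Harbater and van der Put \cite{HP} used valuations of higher rank to find a further necessary condition, the existence of a suitable abelian supplement to $p(G)$. Together with examples of Guralnick, this disproved the conjecture. See \cite{HOPS} for a survey. Theorem~\ref{Thm main} shows that the conjecture cannot be repaired by adding more conditions of this kind.

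The idea is as follows. An Artin--Schreier character of a torus has a support, which is a finite subset of the character lattice. We find conditions, each visible in a finite quotient of $\pi_1$ of bounded order, that force supports to lie on rays with prescribed incidences. Von Staudt's constructions turn these incidences into polynomial equations over $\Q$, as in \cite{Stu}. To get equations over $\Z$, we make a leading coefficient of the form $1-u$ divide one of the form $1-u^a$. Such uses of polynomial divisibility are familiar from Hilbert's tenth problem for polynomial rings \cite{Den}.

The main difficulty is to control \emph{all} covers with a given group. We do this by attaching valuations to certain subgroups of the fundamental group of an affine variety. For absolute Galois groups of fields, this is the theory of rigid elements and commuting pairs \cite{Ware,AEJ,BT}. Those arguments use that a nonzero difference of units is a unit. We replace this by a norm computation for \'etale polynomials, together with Achinger's $K(\pi,1)$ theorem \cite{Ach}.

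Section 1 fixes notation. Section 2 constructs the valuations and deduces a constraint on supports. Section 3 gives a cohomological constraint on leading coefficients, and section 4 combines the two to prove the theorem.

\section{Notation for covers of tori}
\begin{Par}
From now on $p$ is odd. Fix a prime $\ell>p$, and a finite field $\Lambda$ of characteristic different from $p$ and $\ell$ that contains the $p\ell$-th roots of unity. Fix embeddings of the groups $\F_p$ and $\F_\ell$ in $\Lambda^\times$, and an isomorphism $\Z_\ell(1)\cong\Z_\ell$ over $k$. Homomorphisms of profinite groups are continuous.

A function $f$ on a connected $k$-scheme $X$ has an Artin--Schreier character $\theta(f)\colon\pi_1(X)\to\F_p$, and a unit $x$ has a Kummer character $\kappa(x)\colon\pi_1(X)\to\F_\ell$. For a profinite group $\pi$ with characters $\theta\colon\pi\to\F_p$ and $\kappa\colon\pi\to\F_\ell$, write $H^1(\pi;\theta,\kappa)$ for the cohomology of $\Lambda$, with $\pi$ acting through the product of the two characters. We omit $\kappa$ if it is zero. For $\pi=\pi_1(X)$ we write $H^1(X;\theta,\kappa)$; this is the first \'etale cohomology of a local system of rank $1$. The local system attached to $\theta(f)$ is denoted $\mathcal L(f)$.
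\end{Par}

\begin{Par}\label{Par support}
Let $T=\Spec K[M]$ be a torus over an algebraically closed field $K\supseteq k$, with monomials $\chi^m$ for $m\in M$. Kummer theory gives $\Hom(\pi_1(T),\F_\ell)=M/\ell M$. For a subspace $W\subseteq M_\Q$, write $\overline W$ for the image of $W\cap M$ in $M/\ell M$. It has the same dimension as $W$.

Since $\theta(f^p)=\theta(f)$, every character $\theta\colon\pi_1(T)\to\F_p$ is $\theta(f)$ for a unique Laurent polynomial $f$ with no exponent in $pM$. The set of exponents of this $f$ is the \emph{support} $\supp\theta$.

Suppose that $\theta\neq0$ is supported on the ray $\Q_{>0}m$, where $m\in M_\Q$. Passing to the perfection $K[M[1/p]]$ does not change the \'etale site. Applying a power of Frobenius to each term of $f$, we can therefore write $\theta$ uniquely as
\[
\theta=\theta\Big(\sum_h a_h\chi^{hm}\Big),
\]
where $h$ runs through positive rational numbers that are $p$-adic units. The largest $h$ with $a_h\neq0$ is the \emph{degree} of $\theta$ along $m$, and $a_h$ is its \emph{leading coefficient}. The degrees along $m$ and along $pm$ are equal.
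\end{Par}

\begin{Par}\label{Par inertial}
Call a profinite group $D$ \emph{inertial} if it has a normal pro-$p$ subgroup $P$ such that $D/P$ is abelian of order prime to $p$. This property passes to quotients, and to inverse limits along surjections.

An injective homomorphism $w\colon M\to\mathbf R$ defines a monomial valuation on $K(T)$ with value group $w(M)$ and residue field $K$. By ramification theory, its inertia group $D_w\subseteq\pi_1(T)$ is inertial, and the restriction map $M/\ell M\to\Hom(D_w,\F_\ell)$ is injective. If $w$ is negative on some element of $\supp\theta$, then $\theta$ is nonzero on $D_w$. Indeed, the polynomial $f$ of \ref{Par support} then has negative valuation, and this valuation is not divisible by $p$ in $w(M)$. Inertia groups of this kind are the source of the obstruction in \cite{HP}.
\end{Par}

\section{Valuations from inertial subgroups}
In this section we construct one finite group $H$, such that the $H$-covers of any torus satisfy a constraint on supports (Corollary~\ref{Cor control}).

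\begin{Par}\label{Par Z}
Let
\[
Z=\Spec k[u^{\pm1},v_1^{\pm1},v_2^{\pm1},g]\big/\big(g(1-u)-v_1+v_2\big).
\]
Eliminating $v_2$ shows that $Z$ is an affine open subset of $\A^3$. Let $t_1,\ldots,t_4$ be the coordinates of $\Gm^4$. Call a closed subgroup $D\subseteq\pi_1(Z\times\Gm^4)$ \emph{bad} if it is inertial and the following hold after restriction to $D$:
\begin{enumerate}
\item\label{item Kummer} $\kappa(t_1),\ldots,\kappa(t_4)$ are linearly independent, $\kappa(v_1),\kappa(v_2)$ are linearly independent, and $\kappa(u)\neq0$;
\item $\theta(1/v_1)$ and $\theta(1/v_2)$ are nonzero;
\item\label{item wild} $\theta(v_1v_2)$ or $\theta(v_1v_2g^2)$ is nonzero.
\end{enumerate}
We will show that there is no bad subgroup. Until the end of the proof of Proposition~\ref{Prop bad}, suppose that $D$ is one, and let $P$ be its normal pro-$p$ Sylow subgroup.
\end{Par}

\begin{Par}\label{Par c}
Let $S$ be the ring of functions on the universal cover of $Z\times\Gm^4$, and let $S_0\subseteq S$ be the corresponding ring for $Z$. These are domains in which every monic \'etale polynomial splits. Put $V=\Hom(D,\Q_\ell)$. Since $D/P$ is abelian, restriction identifies $V$ with $\Hom(D',\Q_\ell)$ for every open subgroup $D'\subseteq D$. Taking the $\ell$-adic Kummer character of a unit on its stabiliser therefore gives a homomorphism
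\[
c\colon S^\times\to V.
\]
We call $c(x)$ the \emph{class} of $x$. It is constant on $D$-orbits, because conjugation acts trivially on $V$. By \ref{Par Z}\ref{item Kummer}, the four classes $c(t_i)$ are independent, the two classes $c(v_i)$ are independent, and $c(u)\neq0$.

Every connected affine $\F_p$-scheme is a $K(\pi,1)$ \cite[Thm.\ 1.1.1]{Ach}. By Artin vanishing, the fundamental group of an affine $k$-variety of dimension $d$ thus has $\ell$-cohomological dimension at most $d$. Its abelian pro-$\ell$ subgroups are then free $\Z_\ell$-modules of rank at most $d$. We apply this to the image of an $\ell$-Sylow subgroup of $D$, or of an open subgroup of $D$. Taking the variety $Z$, we find that
\[
\Pi=\text{the span of }c(S_0^\times)
\]
has dimension at most $3$. Taking $\PP^1\setminus\{0,1,\infty\}$, we find that $c(x)$ and $c(1-x)$ are linearly dependent whenever $x$ and $1-x$ are units.

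Call two elements of $S$ \emph{adjacent} if their difference is a unit. A \emph{triangle} is a triple of pairwise adjacent elements, and its \emph{sides} are the three differences, up to sign. The last observation says that \emph{the classes of the sides of a triangle lie on an affine line in $V$.}
\end{Par}

\begin{Par}\label{Par polynomial}
Let $f_0,\ldots,f_m\in S$ and $\delta\in S^\times$, and put
\[
F(z)=(z-f_0)\prod_{i=1}^m(z-f_i)^p.
\]
The derivative of $F-\delta$ divides $F$, so $F-\delta$ is \'etale. It splits over $S$, and over $S_0$ if the $f_i$ and $\delta$ lie in $S_0$. Each root $z$ is adjacent to all the $f_i$, and for $f\in S$ we have
\begin{equation}\label{Eq norm}
\prod_z(f-z)=F(f)-\delta.
\end{equation}
We will twice use the following special case. Suppose that the $f_i$ are units, and that $\delta=\varepsilon F(0)$, where $\varepsilon$ and $1-\varepsilon$ are units. Taking $f=0$ and $f=f_0$ in \eqref{Eq norm} shows that the roots are units, and that
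\begin{equation}\label{Eq sum}
\sum_z\big(c(z-f_0)-c(z)\big)=c(\varepsilon)-c(1-\varepsilon).
\end{equation}
\end{Par}

Call a unit $x$ \emph{bounded} if $1-x$ is a unit and $c(1-x)\neq c(x)$. Call it \emph{small} if it is bounded and $c(1-x)=0$.

\begin{Lemma}\label{Lem small}
Let $x\in S_0^\times$ be fixed by $P$, with $c(x)\neq0$ and $\theta(x)|_P\neq0$. Then $1/x$ is a product of $p$ small units of $S_0$, each of class $-c(x)/p$.
\end{Lemma}

\begin{proof}
Write $x=a^p-a=\prod_{j\in\F_p}(a-j)$. The factors are permuted transitively by $P$, so they all have class $c(x)/p$. Hence $1-(a-j)^{-1}=(a-j-1)/(a-j)$ is a unit of class $0$.
\end{proof}

In particular, $v_1$ and $v_2$ are products of small units. The next lemma is the main step. It is where the four coordinates $t_i$ are needed.

\begin{Lemma}\label{Lem cycle}
Let $x_1,\ldots,x_m\in S_0^\times$ be bounded. If $x_1$ and $x_m$ are small with independent classes, then $x_1\cdots x_m\neq1$.
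\end{Lemma}

\begin{proof}
Suppose that the product is $1$. Put $y_0=1$ and $y_i=y_{i-1}/x_i$, so that $y_m=y_0$. Let $\lambda_i\subseteq\Pi$ be the one-dimensional subspace spanned by $c(x_i)$ and $c(1-x_i)$, and put
\[
\gamma_i=c(y_i),\qquad \mu_i=c(y_i-y_{i-1})=\gamma_i+c(1-x_i),\qquad L_i=\gamma_i+\lambda_i.
\]
Since $x_i$ is bounded, $\gamma_{i-1}$ and $\mu_i$ are distinct points of the affine line $L_i$. We also have $\mu_1=\gamma_1\neq0$, $\mu_m=0$, and $\gamma_{m-1}=c(x_m)\neq0$.

We first reorder $x_2,\ldots,x_{m-1}$ so that $0\notin L_i$ for $1<i<m$. Start with the factors whose subspace is $\lambda_m$. For these, $L_i=\gamma_1+\lambda_m$, which misses $0$. From then on, always choose a factor whose subspace does not contain the current point $\gamma\neq0$. If factors remained but no such choice was possible, they would all have subspace $\Q_\ell\gamma$. This subspace would then contain the endpoint $\gamma_{m-1}$, so it would equal $\lambda_m$. But those factors have already been used.

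Now let $z\in S$ be adjacent to $0$ and to all $y_i$. Put $\zeta=c(z)$ and $d_i=c(z-y_i)$. We claim that
\begin{equation}\label{Eq alternative}
d_0\equiv\zeta\pmod\Pi\qquad\text{or}\qquad d_i=\gamma_i\text{ for all }i.
\end{equation}
By \ref{Par c}, each of the triples $(d_i,\gamma_i,\zeta)$ and $(d_{i-1},d_i,\mu_i)$ is collinear. This gives the implication
\begin{equation}\label{Eq propagate}
\zeta\notin L_i\text{ and }d_{i-1}=\gamma_{i-1}\quad\Longrightarrow\quad d_i=\gamma_i,
\end{equation}
because $d_i$ then lies both on $L_i$ and on the line through $\zeta$ and $\gamma_i$.

Suppose that $\zeta\notin\Pi$. If $d_1=\gamma_1$, then \eqref{Eq propagate} gives the second alternative. Otherwise $d_0$ lies on the line through $d_1$ and $\mu_1=\gamma_1$, which is the line through $\zeta$ and $\gamma_1$. It also lies on the line through $\zeta$ and $\gamma_0=0$. These lines are distinct, so $d_0=\zeta$.

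Suppose next that $\zeta\in\Pi$ and $d_0\notin\Pi$. Collinearity of $(d_0,0,\zeta)$ forces $\zeta=0$. As $\gamma_1$ and $\gamma_{m-1}$ are nonzero, it follows that $d_1,d_{m-1}\in\Pi$. A line through $d_0=d_m$ meets $\Pi$ at most once, so $d_1=\mu_1=\gamma_1$ and $d_{m-1}=\mu_m=0$. By our ordering, \eqref{Eq propagate} applies for $1<i<m$ and gives $d_{m-1}=\gamma_{m-1}\neq0$. This contradiction proves \eqref{Eq alternative}.

Since $\dim\Pi\leq3$, some $t_i$ has class outside $\Pi$. Writing $t_i=\prod_{j\in\F_p}(a-j)$, we find a factor $\varepsilon$ with $c(\varepsilon)\notin\Pi$; note that $1-\varepsilon$ is a unit. Replacing $\varepsilon$ by $1/\varepsilon$ if necessary, we may assume that $c(1-\varepsilon)\not\equiv c(\varepsilon)\pmod\Pi$. Apply \ref{Par polynomial} with $f_i=y_i$ and $\delta=\varepsilon F(0)$. No root satisfies the second alternative of \eqref{Eq alternative}, because $c(F(z))=c(\delta)\notin\Pi$. Thus every root satisfies the first, which contradicts \eqref{Eq sum}.
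\end{proof}

\begin{Prop}\label{Prop valuation}
Put $\tau=v_1v_2$. There is a multiplicative non-archimedean valuation $|\cdot|$ on $S_0$, possibly of higher rank and with nonzero support, such that:
\begin{enumerate}
\item\label{item bounded} $|x|\leq1$ for every bounded unit $x$, and $|\tau|<1$;
\item\label{item one unit} if $x$ is a unit with $|1-x|<1$, then $c(x)=0$.
\end{enumerate}
\end{Prop}

\begin{proof}
By Lemmas~\ref{Lem small} and~\ref{Lem cycle}, the monoid generated by the bounded units of $S_0$ contains $\tau$ but no negative power of $\tau$. Enlarge it to a submonoid $\mathcal O\subseteq S_0^\times$ that is maximal with this property. If $x\notin\mathcal O$, then $\tau^{-N}\in x^a\mathcal O$ for some $a,N\geq1$. This cannot hold for both $x$ and $1/x$. Hence $\mathcal O=\{x : |x|\leq1\}$ for a homomorphism $|\cdot|$ from $S_0^\times$ onto a totally ordered abelian group. It satisfies \ref{item bounded}, and $|x|<1$ implies $|x|^a\leq|\tau|$ for some $a\geq1$. If $s_1,s_2,s_3$ are the sides of a triangle in $S_0$, then
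\begin{equation}\label{Eq sides}
|s_1|>|s_2|\quad\Longrightarrow\quad c(s_3)=c(s_1),
\end{equation}
because $\pm s_1/s_2$ is not bounded.

\emph{Step 1: no side of a triangle is strictly larger than both others.} By \eqref{Eq sides}, this holds whenever the three classes are not all equal. After rescaling, a counterexample therefore gives units $x$ and $1-x$, both of class $0$ and of value less than $1$. Choose a root $\sigma$ of $\tau$, of large order prime to $p$, so that $|x|<|\sigma|<1$. Let $\varepsilon$ be a small factor of $v_1$. Then $c(\varepsilon)$ and $c(\sigma)$ are independent. Apply \ref{Par polynomial} to $(f_0,f_1,f_2)=(\sigma,x,1)$ and $\delta=\varepsilon F(0)$. By \eqref{Eq sum}, there is a root $z$ with
\[
c(z-\sigma)-c(z)\notin\Q_\ell\, c(\sigma).
\]
The triangle $(0,\sigma,z)$ shows that $c(z)\neq0$, and by \eqref{Eq sides} that $|z|\leq|\sigma|<1$. Using \eqref{Eq sides} again gives $c(z-1)=0$, so the equation $F(z)=\delta$ yields
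\[
c(z-\sigma)+p\,c(z-x)=c(\varepsilon)+c(\sigma).
\]
If $|z|<|\sigma|$, then $c(z-\sigma)=c(\sigma)$, so $c(z-x)=c(\varepsilon)/p$. If $|z|=|\sigma|$, then $c(z-x)=c(z)$. In both cases $c(z-x)\neq0$. Each of the triangles $(0,x,z)$, $(x,1,z)$, $(0,1,z)$ now has one side of class $0$ and one of nonzero class, so the assertion is known for them. They give in turn $|z-x|<1$, then $|z-1|<1$, and then $1<1$, which is absurd.

\emph{Step 2: if $x_0=x_1+\cdots+x_m$ with all $x_i\in S_0^\times$, then $|x_0|\leq\max_{i\geq1}|x_i|$.} We use the following approximation property:
\begin{equation}\label{Eq approximation}
\begin{gathered}
\text{given }f_0,\ldots,f_m\in S_0\text{ and }y\in S_0^\times,\text{ some }z\in S_0\\
\text{is adjacent to all }f_i\text{ and has }|z-f_0|<|y|.
\end{gathered}
\end{equation}
It follows from \eqref{Eq norm} with $f=f_0$ and $\delta=\tau y^{\deg F}$. Apply it to the partial sums $f_i=x_1+\cdots+x_i$, with $f_0=0$ and with $y$ a term of largest value. Step 1 gives $|z-f_i|\leq|y|$ by induction on $i$. The triangle $(0,x_0,z)$ then gives $|x_0|\leq|y|$.

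\emph{Step 3: extension to $S_0$.} For a value $\rho$, let $I_\rho$ be the additive group generated by the units of value less than $\rho$. By Step 2, no unit $x$ lies in $I_{|x|}$. By \eqref{Eq approximation}, every $f\in S_0$ is a sum of two units, one of which has arbitrarily small value. So either $f$ lies in every $I_\rho$, and we put $|f|=0$; or $f\in x+I_{|x|}$ for a unit $x$, and we put $|f|=|x|$. In both cases $f\in I_\rho$ if and only if $|f|<\rho$. Hence $|f|$ is well defined and ultrametric. It is multiplicative because $xI_\rho=I_{|x|\rho}$ for units $x$, and $I_\rho I_{\rho'}\subseteq I_{\rho\rho'}$.

Finally, let $x$ be as in \ref{item one unit}. Choose $z$ adjacent to $0$, $1$ and $x$ with $|z-1|<1$. Then also $|z-x|<1=|x|$. Two applications of \eqref{Eq sides} give $c(z)=0$ and $c(z)=c(x)$.
\end{proof}

\begin{Prop}\label{Prop bad}
The group $\pi_1(Z\times\Gm^4)$ has no bad subgroup.
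\end{Prop}

\begin{proof}
Take the valuation of Proposition~\ref{Prop valuation}. We have $|v_i|\leq1$, and $|1-u|\geq1$ because $c(u)\neq0$. The equation of $Z$ gives $|g|\leq1$. To contradict \ref{Par Z}\ref{item wild}, it suffices to show that $\theta(f)|_P=0$ for every function $f$ on $Z$ with $|f|\leq|\tau|$.

The polynomial $z(z-f)^p-\tau$ has $p+1$ roots, so $P$ fixes a root $z$. If $|z|\leq|f|$, then $|\tau|\leq|\tau|^{p+1}$, which is false. Thus $|f/z|<1$. It follows that $|z-f|=|z|<1$, and by Proposition~\ref{Prop valuation}\ref{item one unit} that
\[
c(z-f)=c(z)=c(\tau)/(p+1)\neq0.
\]
Neither $1/z$ nor $1/(z-f)$ is a product of small units, since both have value greater than $1$. By Lemma~\ref{Lem small}, the characters $\theta(z)$ and $\theta(z-f)$ vanish on $P$. So does their difference $\theta(f)$.
\end{proof}

\begin{Par}\label{Par H}
Consider the finite quotients of $\pi_1(Z\times\Gm^4)$ through which all characters in \ref{Par Z} factor. The definition of a bad subgroup makes sense in each of them, and the image of a bad subgroup in a smaller such quotient is bad. If all these quotients had a bad subgroup, a compatible choice would exist by compactness, and its limit would be bad. So one of them has no bad subgroup. We fix such a quotient $H$, together with the characters on it listed in \ref{Par Z}.

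Let $\pi$ be a profinite group, and let $\eta,\theta_1,\theta_2\in\Hom(\pi,\F_p)$. We say that $\eta$ is \emph{controlled} by $(\theta_1,\theta_2)$ if there is a homomorphism $\rho\colon\pi\to H$ such that \ref{Par Z}\ref{item Kummer} holds on $\rho(\pi)$, and
\[
\theta_1=\rho^*\theta(1/v_1),\qquad\theta_2=\rho^*\theta(1/v_2),\qquad\eta\in\{\rho^*\theta(v_1v_2),\ \rho^*\theta(v_1v_2g^2)\}.
\]
\end{Par}

\begin{Cor}\label{Cor control}
Let $\pi=\pi_1(T)$ for a torus $T$, and let $\eta$ be controlled by $(\theta_1,\theta_2)$. If $s_1\in\supp\theta_1$ and $s_2\in\supp\theta_2$ are linearly independent, then
\[
\supp\eta\subseteq-\cone(s_1,s_2).
\]
\end{Cor}

\begin{proof}
Suppose that $s\in\supp\eta$ lies outside $-\cone(s_1,s_2)$. Then the convex hull of $s,s_1,s_2$ misses $0$. So there is an injective $w\colon M\to\mathbf R$ that is negative on all three. By \ref{Par inertial}, $\rho(D_w)$ is a bad subgroup of $H$, a contradiction.
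\end{proof}

\section{Cohomology of Artin--Schreier sheaves}
Let $T=\Spec K[M]$ be as in \ref{Par support}. We begin with two elementary lemmas.

\begin{Lemma}\label{Lem restriction}
Let $\theta\in\Hom(\pi_1(T),\F_p)$ and $\kappa\in M/\ell M$.
\begin{enumerate}
\item\label{item residue} If $\supp\theta$ lies in a subspace $W$ and $H^1(T;\theta,\kappa)\neq0$, then $\kappa\in\overline W$.
\item\label{item fibre} Let $m\in M$ be primitive, and let $T'$ be the geometric generic fibre of $\chi^m\colon T\to\Gm$. If $\supp\theta\not\subseteq\Q m$, then $\theta|_{T'}\neq0$, and $H^1(T;\theta)\to H^1(T';\theta)$ is injective.
\end{enumerate}
\end{Lemma}

\begin{proof}
\ref{item residue} Write $T=T_1\times T_2$, where $T_1$ has character lattice $W\cap M$. If $\kappa\notin\overline W$, the local system is an external product whose second factor is a nontrivial Kummer sheaf. That factor has no cohomology, and we conclude by the K\"unneth formula.

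\ref{item fibre} The torus $T'$ has character lattice $M/\Z m$. To find the support of $\theta|_{T'}$, we apply a power of Frobenius to each term whose exponent is outside $\Q m$. No two elements of $\supp\theta$ differ by a factor in $p^{\Z}$, so no cancellation occurs. Thus $\theta|_{T'}\neq0$. The image of $\pi_1(T')$ in $\pi_1(T)$ is a normal subgroup with no invariants in $\Lambda$, so injectivity follows from inflation--restriction.
\end{proof}

\begin{Lemma}\label{Lem nonvanishing}
\leavevmode
\begin{enumerate}
\item\label{item line} If $\theta\neq0$ is supported on a line $W$ and $\kappa\in\overline W$, then $H^1(T;\theta,\kappa)\neq0$.
\item\label{item square} Let $M_0\subseteq M$ be saturated, let $m,m'\in M$ be independent modulo $M_0$, and let $\alpha,\beta\in K[M_0]$ be nonzero. For $s=\alpha\chi^m+\beta\chi^{m'}$, we have $H^1(T;\theta(s^2))\neq0$.
\end{enumerate}
\end{Lemma}

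\begin{proof}
Pullback along a map that is surjective on $\pi_1$ is injective on $H^1$. In \ref{item line}, the local system comes from a direct factor $\Gm$, where it is wildly ramified. It has negative Euler characteristic there by the Grothendieck--Ogg--Shafarevich formula.

The same formula gives $H^1(\A^1,\mathcal L(x^2))\neq0$. For \ref{item square}, restrict to a fibre of $T\to\Spec K[M_0]$ on which $\alpha\beta\neq0$. This fibre receives a map from $\Gm^2$ along which $s$ pulls back to $x^N+y^N$, for some $N\geq1$. That function has geometrically irreducible generic fibre, so it is surjective on $\pi_1$. Hence so is $s\colon T\to\A^1$.
\end{proof}

The next result is a partial converse to \ref{item square}. It rests on the vanishing of cohomology for nondegenerate Laurent polynomials \cite{AS,DL}. We give the argument because our coefficient field is finite.

\begin{Prop}\label{Prop trinomial}
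Let $m_1,m_3\in M_\Q$ be independent, and put $m_2=(m_1+m_3)/2$. Let $\theta_i$ be supported on $\Q_{>0}m_i$, with $\theta_1,\theta_3\neq0$, and suppose that $H^1(T;\theta_1+\theta_2+\theta_3)\neq0$. Then $\theta_2\neq0$. If $h_i$ and $a_i$ are the degree and leading coefficient of $\theta_i$ along $m_i$, then
\[
\frac1{h_1}+\frac1{h_3}=\frac2{h_2}\qquad\text{and}\qquad a_1^{N/h_1}a_3^{N/h_3}a_2^{-2N/h_2}\in\F_p^\times
\]
for any integer $N\geq1$ that makes the exponents integral.
\end{Prop}

\begin{proof}
By the K\"unneth formula, we may assume that $M$ has rank $2$. Replace $M$ by the lattice $M[1/p]\cap(\Z_{(p)}m_1+\Z_{(p)}m_3)$. This does not change the perfection of $T$. Now $m_1,m_2,m_3$ are pairwise independent in $M/pM$, and the sum $f$ of the three expressions in \ref{Par support} lies in $K[M]$. The convex hull $\Delta$ of $0$ and the exponents of $f$ is spanned by $0$ and the points $h_im_i$.

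Let $E$ be a face of $\Delta$ not containing $0$. The part $f_E$ of $f$ supported on $E$ consists of leading terms, and
\[
df_E=\sum_{h_im_i\in E}h_ia_i\chi^{h_im_i}\,d\log\chi^{m_i}.
\]
Suppose that $df_E$ vanishes at a point of $T$. By pairwise independence, $E$ contains three leading exponents. So $\theta_2\neq0$ and the $h_im_i$ are collinear, which is the first identity. At that point we have
\[
h_1a_1\chi^{h_1m_1}=h_3a_3\chi^{h_3m_3}=-\tfrac12h_2a_2\chi^{h_2m_2}.
\]
Raising these to the powers $N/h_1$, $N/h_3$ and $-2N/h_2$ and multiplying gives the second assertion. It remains to show that $H^1(T,\mathcal L(f))=0$ if none of the forms $df_E$ has a zero on $T$.

Let $m$ be the primitive vector on the ray of $m_2$. Choose a toric compactification $j\colon T\to\overline T$ whose fan refines the normal fan of $\Delta$, and on which $\chi^m$ extends to a map to $\PP^1$. We claim that $Rj_*\mathcal L(f)$ vanishes at each closed point $x$ over $\infty$.

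Let $\sigma$ be the cone of the orbit of $x$, and let $U$ be its affine chart. The linear forms in the relative interior of $\sigma$ are negative on $m$. A positive multiple of $m$ lies in $\Delta$, so they attain their minimum on a face $E$ not containing $0$. Choose a vertex $e$ of $E$ and put $q=\chi^{-e}$. This is a regular function on $U$ that vanishes at $x$. The function $\Phi(t,y)=q(y)f(ty)$ is regular on $T\times U$, and $\Phi(-,x)$ is a nonzero multiple of a translate of $f_E$. Thus both maps
\[
U\xleftarrow{\ \text{action}\ }T\times U\xrightarrow{\ (\Phi,\,\mathrm{pr}_2)\ }\A^1\times U
\]
are smooth at $(1,x)$. If $\lambda$ is the coordinate on $\A^1$, then $f$ and $\lambda/q$ have the same pullback to $T\times T$. By smooth base change, it suffices to show that $R(1\times j)_*\mathcal L(\lambda/q)$ vanishes on $\A^1\times\{x\}$.

The extension by zero of $\mathcal L(\lambda\mu)$ from $\A^1\times\A^1$ to $\A^1\times\PP^1$ is universally locally acyclic over $\PP^1$ \cite[Thm.\ 2.4.4]{KL}. Let $\mathcal M$ be its base change along $1/q\colon U\to\PP^1$. By \cite[Th.\ finitude, App.\ 2.10]{SGA}, local acyclicity gives
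\[
R(1\times j)_*\mathcal L(\lambda/q)\cong\mathcal M\otimes\mathrm{pr}_2^*Rj_*\Lambda.
\]
Since $\mathcal M$ vanishes where $q=0$, the claim follows.

By proper base change, $\mathcal L(f)$ has no cohomology on the base change of $T\to\Gm$ to the fraction field of the henselisation of $\PP^1$ at $\infty$. So every class in $H^1(T,\mathcal L(f))$ dies on the geometric generic fibre. It is zero by Lemma~\ref{Lem restriction}\ref{item fibre}.
\end{proof}

\section{Diophantine systems}
We first put Hilbert's tenth problem in a form in which no variable vanishes modulo $\ell$.

\begin{Par}\label{Par system}
A \emph{system} consists of a finite set $\mathcal A$ of variables, with a distinguished element $1$ and an involution $a\mapsto-a$, together with:
\begin{itemize}[itemsep=0pt]
\item a residue $\bar a\in\F_\ell^\times$ for each $a\in\mathcal A$, with $\bar1=1$ and $\overline{-a}=-\bar a$;
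\item a finite list of equations of the forms $a+b+c=0$ and $a\cdot b=c$;
\item a subset of \emph{marked} variables, containing $1$.
\end{itemize}
A \emph{solution} is a map $\nu\colon\mathcal A\to\Z_{(\ell)}$ that lifts the residues, satisfies the equations, has $\nu(1)=1$ and $\nu(-a)=-\nu(a)$, and takes marked variables to $\Z$.

We always include the equations $a\cdot1=a$ and $(-1)\cdot a=-a$. We also assume that $\mathcal A$ contains variables named $2,3,\ldots,p$ and $1/2$, and variables $a/4$ and $3a/4$ for each marked $a$, with equations that force the values indicated by their names. Since $\ell>p$, these can be adjoined as unmarked variables without affecting solvability.
\end{Par}

\begin{Lemma}\label{Lem H10}
The set of systems without a solution is not recursively enumerable.
\end{Lemma}

\begin{proof}
The set of polynomial equations without an integer solution is not recursively enumerable \cite{Mat}. By adding unknowns, any such equation can be rewritten using equations of the forms $x=1$, $x+y=z$ and $x+y+\ell xy=z$. Indeed, $xy=z$ is equivalent to $x+y+\ell xy=x+y+\ell z$. Replace each unknown $x$ by a marked variable $x'=1+\ell x$ of residue $1$. The equations become
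\[
x'=(\ell-1)+2,\qquad x'+y'=z'+1,\qquad x'y'=z'.
\]
Introducing variables for the sums $x'+y'$ and the constants $2,\ldots,\ell-1$, all of which have nonzero residue, gives a system.
\end{proof}

\begin{Par}\label{Par vectors}
Fix a system, and let $\mathcal V=(\mathcal A\sqcup\{0\})^3\setminus\{0\}$. Each $m\in\mathcal V$ has a residue $\bar m\in\F_\ell^3$. We write $ae_i$ for the vector with $a$ in position $i$ and $0$ elsewhere.

Three vectors form a \emph{circuit} if their residues are pairwise independent and their sum is formally zero. The latter means that each coordinate of the sum reads, up to order, $0+0+0$, or $a+(-a)+0$, or the left side of an additive equation of the system. A vector $m'$ is a \emph{multiple} of $m$ if there is $a\in\mathcal A$ such that, for each $i$, either $m_i=m_i'=0$ or $a\cdot m_i=m_i'$ is an equation of the system. Finally, let
\[
\mathcal B=\{(i,j,j) : 0\leq i\leq p,\ 1\leq j\leq p\},
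\]
which we view both as a subset of $\Z^3$ and as a subset of $\mathcal V$.
\end{Par}

\begin{Par}\label{Par model}
A \emph{model} of the system on a profinite group $\pi$ consists of an injective linear map $\kappa\colon\F_\ell^3\to\Hom(\pi,\F_\ell)$ and nonzero characters $\theta_m,\eta_a\in\Hom(\pi,\F_p)$, for $m\in\mathcal V$ and $a$ marked, satisfying the following conditions.
\begin{enumerate}[label=(M\arabic*)]
\item\label{M residue} $H^1(\pi;\theta_m,\kappa(\bar m))\neq0$ for all $m$.
\item\label{M circuit} For each circuit $(m_1,m_2,m_3)$, in any order, $\theta_{m_3}$ is controlled by $(\theta_{m_1},\theta_{m_2})$.
\item\label{M multiple} $H^1(\pi;\theta_m+\theta_{m'})\neq0$ if $m'$ is a multiple of $m$.
\item\label{M box} $H^1(\pi;\theta_{m_1}+2\theta_{m_2}+\theta_{m_3})\neq0$ if $m_1,m_2,m_3\in\mathcal B$ satisfy $m_1+m_3=2m_2$, with $m_1,m_3$ independent over $\Q$.
\item\label{M Frobenius} $\theta_{(0,p,p)}=\theta_{(0,1,1)}$ and $\theta_{(p,p,p)}=\theta_{(1,1,1)}$.
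\item\label{M eta} $\eta_a$ is controlled by $(\theta_{(a/4,0,-1/2)},\theta_{(-3a/4,0,-1/2)})$, and $\eta_1=\theta_{(0,0,2)}$.
\item\label{M square} $H^1(\pi;\alpha+\beta_a+\eta_a)\neq0$ for marked $a$, where
\[
\alpha=\theta_{(0,2,0)}-2\theta_{(1,2,0)}+\theta_{(2,2,0)},\qquad\beta_a=2\theta_{(0,1,1)}-2\theta_{(a,1,1)}.
\]
\end{enumerate}
A model on a quotient of $\pi$ pulls back to a model on $\pi$.
\end{Par}

\begin{Lemma}\label{Lem existence}
If the system has a solution, then it has a model on $\pi_1(\Gm^4)$.
\end{Lemma}

\begin{proof}
Extend the solution $\nu$ to vectors, with $\nu(0)=0$. Choose a positive integer $N\equiv1\pmod\ell$ such that $N\nu(m)\in2\Z^3$ for all $m$. View $\Z^3$ inside the character lattice $\Z^4$. Let $\kappa$ be the inclusion $\F_\ell^3\subseteq\F_\ell^4$, and put
\[
[m]=\chi^{N\nu(m)},\qquad\theta_m=\theta([m]).
\]
Then \ref{M residue} and \ref{M multiple} follow from Lemma~\ref{Lem nonvanishing}\ref{item line}; note that $\theta_m+\theta_{m'}\neq0$ because $p$ is odd. In \ref{M box}, the function $[m_1]+2[m_2]+[m_3]$ is the square of a binomial, so Lemma~\ref{Lem nonvanishing}\ref{item square} applies with $M_0=0$. Condition \ref{M Frobenius} holds because $\theta(f^p)=\theta(f)$.

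To verify that a character is controlled, we give a morphism $\Gm^4\to Z$, and take for $\rho$ the homomorphism induced by its graph $\Gm^4\to Z\times\Gm^4$. For \ref{M circuit}, use
\[
v_1=[m_1]^{-1},\qquad v_2=[m_2]^{-1},\qquad u=v_2/v_1,\qquad g=v_1.
\]
Now put $u=[e_1]$, $x=[e_2]$ and $y=[e_3]$. For marked $a$, the quotient $q_a=(1-u^{\nu(a)})/(1-u)$ is a nonzero Laurent polynomial in $u$. Put $\eta_a=\theta(q_a^2y^2)$, which is nonzero. For \ref{M eta}, use this $u$ and
\[
v_1=[(-a/4,0,1/2)],\qquad v_2=[(3a/4,0,1/2)],\qquad g=q_av_1,
\]
so that $v_1v_2g^2=q_a^2y^2$. In both constructions, \ref{Par Z}\ref{item Kummer} holds because the Kummer character of $[m]$ is $\bar m$. Finally,
\[
\alpha+\beta_a+\eta_a=\theta\big(((1-u)x+q_ay)^2\big),
\]
so \ref{M square} follows from Lemma~\ref{Lem nonvanishing}\ref{item square}.
\end{proof}

For the converse, fix a model on $\pi_1(T)$, where $T=\Spec k[M]$ is a torus of any dimension. The next three lemmas extract a solution from it.

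\begin{Lemma}\label{Lem rays}
Each $\theta_m$ is supported on a ray. The line $W_m$ spanned by this ray satisfies $\overline{W_m}=\F_\ell\,\kappa(\bar m)$. The three rays of a circuit have generators with sum zero. If $m'$ is a multiple of $m$, then $W_{m'}=W_m$.
\end{Lemma}

\begin{proof}
Let $W_m$ be the span of $\supp\theta_m$. By \ref{M residue} and Lemma~\ref{Lem restriction}\ref{item residue}, we have $\kappa(\bar m)\in\overline{W_m}$. Let $(m_1,m_2,m_3)$ be a circuit, and write $W_i=W_{m_i}$. Since $\bar m_2$ and $\bar m_3$ are independent, $W_2$ and $W_3$ are not one and the same line. So there are independent $s_2\in\supp\theta_{m_2}$ and $s_3\in\supp\theta_{m_3}$. Corollary~\ref{Cor control} gives
\begin{equation}\label{Eq cone}
\supp\theta_{m_1}\subseteq-\cone(s_2,s_3).
\end{equation}
Suppose that $W_1$ is not a line. Then it is the plane spanned by $s_2$ and $s_3$. Choose $s_1\in\supp\theta_{m_1}$ independent of $s_3$. Applying Corollary~\ref{Cor control} to $s_1$ and $s_3$ gives $W_2\subseteq W_1$. Thus $\overline{W_1}$ is spanned by $\kappa(\bar m_1)$ and $\kappa(\bar m_2)$.

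However, every $m\in\mathcal V$ belongs to two circuits whose residues span different planes. Indeed, if $e_i$ is not proportional to $\bar m$, then $m$ lies in a circuit with some $ae_i$: cancel the $i$-th coordinate of $m$ if it is nonzero, and add $e_i$ if it is zero. The resulting planes $\langle\bar m,e_i\rangle$ cannot all be equal. Hence every $W_m$ is a line.

The cone in \eqref{Eq cone} contains no line, so $\supp\theta_m$ lies on a ray. The three lines of a circuit are distinct, so \eqref{Eq cone} gives a relation among their rays with all coefficients positive. The last assertion follows from \ref{M multiple} and Proposition~\ref{Prop trinomial}, with $\theta_2=0$.
\end{proof}

\begin{Lemma}\label{Lem coordinates}
There is a map $\nu\colon\mathcal A\to\Z_{(\ell)}$ with all the properties of a solution, except possibly integrality of the marked variables. Moreover, there is an embedding $\Q^3\subseteq M_\Q$ under which each $\theta_m$ is supported on $\Q_{>0}\,\nu(m)$.
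\end{Lemma}

\begin{proof}
Lemma~\ref{Lem rays} gives $W_{ae_i}=W_{e_i}$ and $W_{-m}=W_m$. The lines $W_{e_1},W_{e_2},W_{e_3}$ are independent, since their reductions are. Suppose that $m$ has at least two nonzero coordinates. Let $a$ be one of them, in position $i$, and let $m'$ be obtained by replacing it with $0$. The circuit $(m,-m',-ae_i)$ shows that $W_m$ lies in $W_{m'}+W_{e_i}$ and differs from both summands. By induction, $W_m$ lies in the sum of the $W_{e_j}$ with $m_j\neq0$, and projection along $W_{e_i}$ maps $W_m$ onto $W_{m'}$.

Choose generators $b_i$ of $W_{e_i}\cap(M\otimes\Z_{(\ell)})$ that reduce to $\kappa(e_i)$. The line $W_{(1,1,1)}$ reduces to the span of $\kappa(1,1,1)$. After rescaling the $b_i$ by units congruent to $1$ modulo $\ell$, it is therefore spanned by $b_1+b_2+b_3$. Use the $b_i$ as coordinates.

The projection property shows that $W_{(a,1,1)}=(\nu_1(a):1:1)$ for some $\nu_1(a)\in\Q$. By Lemma~\ref{Lem rays}, this number lies in $\Z_{(\ell)}$ and reduces to $\bar a$. Define $\nu_2$ and $\nu_3$ in the same way, and put $\nu_i(0)=0$. Comparing two projections gives $W_{(a,b,1)}=(\nu_1(a):\nu_2(b):1)$, and hence $W_{(a,b,0)}=(\nu_1(a):\nu_2(b):0)$. By symmetry and a further comparison of projections,
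\[
W_{(a,b,c)}=(\nu_1(a):\nu_2(b):\nu_3(c))
\]
for every vector in $\mathcal V$. As $(a,a,a)$ is a multiple of $(1,1,1)$, the $\nu_i$ are equal to a single map $\nu$, with $\nu(1)=1$.

If $a\cdot b=c$ is an equation, then $(c,a,0)$ is a multiple of $(b,1,0)$, so $\nu(c)=\nu(a)\nu(b)$. The circuit $((1,1,0),(-1,0,1),(0,-1,-1))$ gives $\nu(-1)=-1$, and so $\nu(-a)=-\nu(a)$. If $a+b+c=0$ is an equation, the circuit $((a,1,0),(b,0,1),(c,-1,-1))$ gives $\nu(a)+\nu(b)+\nu(c)=0$.

The ray of $\theta_m$ is spanned by $\pm\nu(m)$. By Lemma~\ref{Lem rays}, the sign is constant on each circuit. The circuits $(m,-m',-ae_i)$ connect all of $\mathcal V$, so the sign is independent of $m$. If it is negative, replace each $b_i$ by $-b_i$.
\end{proof}

\begin{Lemma}\label{Lem integral}
If $a$ is marked, then $\nu(a)\in\Z$.
\end{Lemma}

\begin{proof}
Write $h(m)$ for the degree of $\theta_m$ along $\nu(m)$. We first show that
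\begin{equation}\label{Eq degrees}
h(0,1,1)=h(1,1,1).
\end{equation}
For $(i,j,j)\in\mathcal B$, put $r(i,j)=1/h(i,j,j)$. By \ref{M box} and Proposition~\ref{Prop trinomial}, the value of $r$ at the midpoint of two independent vectors is the average of its values at those vectors. So $r(-,1)$ and $r(-,p)$ are affine functions, with slopes $s$ and $s'$ say. The pairs $\{(0,1),(2,p)\}$ and $\{(2,1),(0,p)\}$ have the same midpoint, which gives $s=s'$. By \ref{M Frobenius} and \ref{Par support}, we have $r(0,p)=r(0,1)$ and $r(p,p)=r(1,1)$, which gives $s=ps'$. Hence $s=0$, proving \eqref{Eq degrees}. Write $h$ for this common degree.

Let $t$ be a primitive monomial with exponent on the line $W_{e_1}$. Let $T'$ be its geometric generic fibre, a torus over $K=\overline{k(t)}$. By \ref{M eta} and Corollary~\ref{Cor control},
\[
\supp\eta_a\subseteq\cone\big((-\nu(a)/4,0,1/2),\ (3\nu(a)/4,0,1/2)\big).
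\]
Restriction to $T'$ forgets the first coordinate. By Lemma~\ref{Lem restriction}\ref{item fibre}, the restrictions of $\alpha$, $\beta_a$ and $\eta_a$ are nonzero. They are supported on the rays through $(2,0)$, $(1,1)$ and $(0,2)$ respectively. By \ref{M square} and the same lemma, Proposition~\ref{Prop trinomial} applies to them.

Let $d$, $d_a$ and $d_a'$ be their degrees along these vectors. Choose a splitting $T\cong\Gm\times T''$ with first coordinate $t$, and let $A$, $B_a$ and $C_a$ be the leading coefficients. They are nonzero elements of $k[t^{\pm1/p^\infty}]$. For $\zeta\in k^\times$, let $\ord_\zeta$ be the order of vanishing on this ring, normalised by $\ord_\zeta(t-\zeta)=1$. The proposition gives
\begin{equation}\label{Eq orders}
\frac{2\ord_\zeta B_a}{d_a}=\frac{\ord_\zeta A}{d}+\frac{\ord_\zeta C_a}{d_a'}\geq\frac{\ord_\zeta A}{d}.
\end{equation}
For $a=1$ equality holds, since $\eta_1=\theta_{(0,0,2)}$ makes $C_1$ a monomial.

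By \eqref{Eq degrees}, both summands of $\beta_1$ contribute to $B_1$. So $d_1=h$, and up to a unit $B_1=1-\lambda t^e$. Here $\lambda\in k^\times$, and $e\in\Z[1/p]$ is the nonzero number with $t^e=\chi^{(h,0,0)}$. By \eqref{Eq orders}, the zeros of $B_1$ are zeros of $A$, and hence of $B_a$. Thus $B_a$ is not a monomial, so both summands of $\beta_a$ contribute to it. It follows that $d_a=h$, and that up to a unit $B_a=1-\lambda't^{\nu(a)e}$ with $\lambda'\in k^\times$. Now \eqref{Eq orders} gives
\[
\ord_\zeta(1-\lambda t^e)\leq\ord_\zeta(1-\lambda't^{\nu(a)e})\qquad\text{for all }\zeta\in k^\times.
\]
Write $e=p^ib$ and $\nu(a)e=p^{i'}b'$, where $b$ and $b'$ are integers prime to $p$. The zeros on the left form a coset of $\mu_{|b|}$ and have order $p^i$. Those on the right form a coset of $\mu_{|b'|}$ and have order $p^{i'}$. Therefore $b$ divides $b'$ and $i\leq i'$, so $\nu(a)\in\Z$.
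\end{proof}

Theorem~\ref{Thm main} is the case $Y=\Gm^{r-4}\times\A^{n-r}$ of the following result.

\begin{Thm}\label{Thm toric}
Let $k$ be algebraically closed of odd characteristic $p$. Let $Y$ be a normal toric variety over $k$, and put $X=\Gm^4\times Y$. From a system one can compute a finite list of finite groups, such that the system has a solution if and only if one of these groups lies in $\pi_A(X)$. Consequently, the set of finite groups outside $\pi_A(X)$ is not recursively enumerable, and membership of $\pi_A(X)$ is undecidable.
\end{Thm}

\begin{proof}
Let $T$ be the open torus of $X$. We have surjections
\[
\pi_1(T)\twoheadrightarrow\pi_1(X)\twoheadrightarrow\pi_1(\Gm^4).
\]
By Lemma~\ref{Lem existence}, a solution gives a model on $\pi_1(\Gm^4)$, and hence on $\pi_1(X)$. Conversely, a model on $\pi_1(X)$ gives one on $\pi_1(T)$, and hence a solution by Lemmas~\ref{Lem coordinates} and~\ref{Lem integral}.

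A model on $\pi$ is witnessed by finitely many homomorphisms from $\pi$ to fixed finite groups. There is one to $\F_\ell^3$ for $\kappa$, one to $\F_p$ for each $\theta_m$ and $\eta_a$, and one to $H$ for each control condition. For each nonvanishing condition, there is one to $\Lambda\rtimes\Lambda^\times$, given by a cocycle that is not a coboundary. The number of these homomorphisms can be read off from the system. The model descends to the image of their product, whose order is therefore at most a computable bound $B$.

The group $H$ and its characters are a finite amount of data, independent of the system. So we can list the groups of order at most $B$ that carry a model, by exhaustive search. The system has a model on $\pi_1(X)$ if and only if a group on this list is a quotient of $\pi_1(X)$. This proves the first assertion. An enumeration of the groups outside $\pi_A(X)$ would now give an enumeration of the systems without a solution, contrary to Lemma~\ref{Lem H10}.
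\end{proof}

\begin{Par}
Our proof does not cover tori of dimension $2$ or $3$, because Lemma~\ref{Lem cycle} needs one more independent Kummer character than the dimension of $Z$. It also does not cover $p=2$. There $\theta(s^2)=\theta(s)$, so Lemma~\ref{Lem nonvanishing}\ref{item square} fails. A possible substitute is the identity $[x+y]=[x]+[y]+V(xy)$ in Witt vectors of length $2$, but we have not carried this out.
\end{Par}

\end{document}
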